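\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Id}{\mathbb{I}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\wc}{w_{\mathrm{c}}}
\newcommand{\msol}{m_{\mathrm{sol}}}

\title[A semicircle law for square-integrable solutions]{Anomalous decay for the focusing nonlinear Schr\"odinger equation: A semicircle law for all square-integrable solutions}
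\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Bilman and Miller proved that general rogue waves of infinite order, a finite-dimensional family of $L^2$ solutions of the focusing nonlinear Schr\"odinger equation, develop a semicircular profile of height $t^{-1/3}$ and width $t^{2/3}$. We establish the corresponding law for every $L^2$ solution. Each real atom of the spectral measure of the initial condition produces one semicircle, determined by the position and mass of the atom, whatever solitons and radiation are present. We deduce that there are Schwartz-class initial conditions without eigenvalues whose solutions decay no faster than $t^{-1/3}$, and that no solitonless solution spreads more slowly than $t^{2/3}$. For the rogue waves themselves we prove that the law is uniform on the whole line and find the exact decay constant.
\end{abstract}
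\maketitle

\section{Introduction}
The focusing nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
\ii q_t+\tfrac12q_{xx}+|q|^2q=0,\qquad (x,t)\in\R^2,
\end{equation}
describes the envelope of nearly monochromatic waves on deep water and in optical media. In 1972, Zakharov and Shabat \cite{ZS} found that it is integrable, and in 1987, Tsutsumi \cite{Tsutsumi} proved that it is globally well posed in $L^2(\R)$. Each initial condition in $L^2(\R)$ generates a unique solution in $C(\R;L^2)\cap L^8_{\rm loc}(\R;L^4)$, which depends continuously on it over bounded time intervals and conserves the mass $\int|q|^2\dd x$ (see also \cite[Section 4.6]{Cazenave}). Schwartz data give Schwartz solutions. By a \emph{solution} of \eqref{nls} we always mean one of these $L^2$ solutions.

For generic data in the weighted space $H^{1,1}(\R)$, the solution resolves into finitely many solitons and radiation of size $t^{-1/2}$ \cite{BJM}. Genericity excludes real spectral singularities; the effect of a single one was studied by Kamvissis \cite{Kamvissis}. For the defocusing equation, Chen \cite{Chen} recently found the asymptotic amplitude for all $L^2$ data. There all of the mass spreads on the scale $x\sim t$.

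The \emph{general rogue waves of infinite order} $\Psi(x,t)$ behave differently. The first of them was found by Suleimanov \cite{Suleimanov} and by Bilman, Ling, and Miller \cite{BLM}. They arise as limits of iterated Darboux transformations \cite{BB,BM22} and in the dispersive regularization of Talanov's self-focusing solutions \cite{BuJM}. Extending \cite{BLM}, Bilman and Miller \cite[Theorems 1.9 and 1.22]{BM} proved that every nonzero member of this family, suitably scaled, has mass $8$ and satisfies
\begin{equation}\label{BMlaw}
t^{\frac13}|\Psi(wt^{\frac23},t)|=\tfrac13\sqrt{54^{\frac23}-w^2}+O(t^{-\frac16}),\qquad t\to+\infty,
\end{equation}
uniformly on compact subsets of $|w|<54^{1/3}$. They also computed the phase and the first correction. Later work treats a degenerate limit within the family \cite{BM25} and a lattice analogue \cite{AK}. The proof of \eqref{BMlaw} relies on an explicit Riemann-Hilbert problem, and the solutions it covers decay only like $|x|^{-3/4}$ in space.

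In this paper we identify the spectral feature responsible for \eqref{BMlaw} and prove a semicircle law for \emph{every} solution. We assume no smoothness, spatial decay, or genericity. The law applies in particular to Schwartz data, and it shows that anomalous decay occurs there too. We start with the spectral object that governs it.

\subsection{Mathematical definition of the spectral measure}
An asterisk denotes complex conjugation, $\sigma_j$ are the Pauli matrices, and $\be_1,\be_2$ is the standard basis of $\C^2$. Vectors carry the Euclidean norm and matrices the operator norm. We write $\HH:=\C_+\cup\R$, $\eta:=\Im\lambda$, and $\theta:=\lambda x+\lambda^2t$. The Zakharov-Shabat system is
\begin{equation}\label{ZS}
\boldsymbol\psi_x=\mathbf X\boldsymbol\psi,\qquad \mathbf X:=\begin{bmatrix}-\ii\lambda&q\\-q^*&\ii\lambda\end{bmatrix}.
\end{equation}

\begin{proposition}[Jost solutions]\label{p:Jost}
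For $\lambda\in\C_+$ the system \eqref{ZS} has unique solutions $\bj^\pm(\lambda;x,t)\ee^{\pm\ii\theta}$ with $\bj^-\to\be_1$ as $x\to-\infty$ and $\bj^+\to\be_2$ as $x\to+\infty$. The vectors $\bj^\pm$ are analytic in $\lambda$, depend continuously on $q(\diamond,t)\in L^2$ uniformly in $x$, and satisfy $0<|\bj^\pm|\le1$. The function $a(\lambda):=\det(\bj^-,\bj^+)$ is independent of $(x,t)$ and is not identically zero, and $|\bj^\mp|\to|a|$ as $x\to\pm\infty$.
\end{proposition}

For $\lambda\in\C_+$ and a positive measure $\mu$ on $\HH$, set $U[\mu](\lambda):=\int K(\lambda,\zeta)\dd\mu(\zeta)$, where
\begin{equation}\label{kernel}
K(\lambda,\zeta):=\frac1{4\Im\zeta}\ln\left|\frac{\lambda-\zeta^*}{\lambda-\zeta}\right|\quad(\zeta\in\C_+),\qquad
K(\lambda,\zeta):=\frac{\eta}{2|\lambda-\zeta|^2}\quad(\zeta\in\R).
\end{equation}
By the theorems of Riesz and Herglotz, a nonnegative superharmonic function $u\not\equiv+\infty$ on $\C_+$ has a unique representation $u=c\eta+U[\mu]$ with $c\ge0$ and $\int(1+|\zeta|^2)^{-1}\dd\mu<\infty$. We call $\mu$ \emph{the measure of $u$} and write $\|\mu\|:=\mu(\HH)$.

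The \emph{spectral measure} $\nu$ of a solution is the measure of $-\ln|a|$. An eigenvalue, meaning a zero $\zeta\in\C_+$ of $a$, carries mass $4\Im\zeta$ times its multiplicity, and $\nu$ has no other mass in $\C_+$. We call $q$ \emph{solitonless} if it has no eigenvalues. On $\R$, the measure $\nu$ has the radiation density $-\pi^{-1}\ln|a|^2$ and possibly a singular part. A \emph{real atom} of mass $m$ at $\xi$ corresponds to the singular inner factor $\exp(-\ii m/(2(\lambda-\xi)))$ of $a$.

\subsection{Exact properties}
Let $\nu^\pm_{x,t}$ be the measure of $u^\pm(\lambda;x,t):=-\ln|\bj^\pm(\lambda;x,t)|$, and let
\[
M^-(x,t):=\int_{-\infty}^x|q(y,t)|^2\dd y,\qquad M^+(x,t):=\int_x^{+\infty}|q(y,t)|^2\dd y.
\]

\begin{proposition}[Trace formulae]\label{p:trace}
We have $-\ln|a|=U[\nu]$ and $u^\pm=U[\nu^\pm_{x,t}]$, with
\[
\|\nu\|=M^-+M^+,\qquad \|\nu^\pm_{x,t}\|=M^\pm(x,t),\qquad \nu^\pm_{x,t}(\R)=0.
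\]
\end{proposition}

The formula for $\|\nu\|$ is the classical trace formula; for rough data see Koch and Tataru \cite{KT}. Below, $\bj_0^\pm:=\bj^\pm(\lambda;0,0)$.

\begin{proposition}[Transfer matrix]\label{p:transfer}
There is a matrix $\bE(\lambda;x,t)$, entire in $\lambda$ and solving \eqref{ZS}, with $\det\bE=1$, $\bE(\lambda^*)=\sigma_2\bE(\lambda)^*\sigma_2$, and $\bE\bj_0^\pm=\bj^\pm\ee^{\pm\ii\theta}$. It depends continuously on $q(\diamond,0)\in L^2$. For $\lambda\in\C_+$ and $\bn\in\C^2$,
\begin{equation}\label{three}
a\bE\bn=W^+\ee^{-\ii\theta}\bj^-+W^-\ee^{\ii\theta}\bj^+,\qquad W^+:=\det(\bn,\bj_0^+),\quad W^-:=\det(\bj_0^-,\bn).
\end{equation}
Each of the three numbers
\begin{equation}\label{triangle}
\ell_1:=|\bj_0^+||\bj^-|\ee^{\Im\theta},\qquad \ell_2:=|\bj_0^-||\bj^+|\ee^{-\Im\theta},\qquad \ell_3:=|a|\|\bE\|
\end{equation}
is at most the sum of the other two. In particular,
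\begin{equation}\label{Ebound}
0\le\ln\|\bE(\lambda)\|=\ln\|\bE(\lambda^*)\|\le\ln2+|\Im\theta|+U[\nu](\lambda),\qquad\lambda\in\C_+.
\end{equation}
\end{proposition}

Propositions~\ref{p:Jost}--\ref{p:transfer} are proved in Appendix~\ref{a:elementary}.

\subsection{Asymptotic properties of an arbitrary solution}
For $m\ge0$ define
\begin{equation}\label{Adef}
\rho:=(m/4)^{\frac13},\qquad \wc:=3\rho,\qquad A_m(w):=\tfrac13\sqrt{\max\{0,\wc^2-w^2\}}.
\end{equation}
Then $\int_\R A_m^2\dd w=m$, and $A_8$ is the profile in \eqref{BMlaw}.

\begin{theorem}[Semicircle law]\label{t:law}
Let $q$ be any solution and let $\xi\in\R$. Set $m:=\nu(\{\xi\})$ and $\msol:=\nu(\xi+\ii(0,\infty))$. For every $w\neq0$, and also for $w=0$ if $\msol=0$,
\begin{equation}\label{law}
\lim_{t\to+\infty}M^-(-2\xi t+wt^{\frac23},t)=\nu(\{\Re\zeta>\xi\})+\msol\mathbf 1_{w>0}+\int_{-\infty}^wA_m(s)^2\dd s.
\end{equation}
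\end{theorem}

Theorem~\ref{t:law} is proved in Section~\ref{s:mass}. It shows that the asymptotic velocity distribution of the mass is the image of $\nu$ under $\zeta\mapsto-2\Re\zeta$. In a window of width $t^{2/3}$ moving with velocity $-2\xi$, one sees a point mass due to the solitons of that velocity, a semicircle due to the real atom at $\xi$, and nothing else.

The integrated law \eqref{law} would still permit rapid oscillation of $|q|$. The next theorem excludes this in the mean. The Galilean boost $q^\xi(x,t):=\ee^{2\ii\xi(x-\xi t)}q(x-2\xi t,t)$ is a solution for which $a(\lambda)$ is replaced by $a(\lambda+\xi)$. Put $Q(w,t):=t^{1/3}q^\xi(wt^{2/3},t)$.

\begin{theorem}[Amplitude and wavenumber]\label{t:strong}
In the setting of Theorem~\ref{t:law}, let $I$ be a compact interval, with $0\notin I$ if $\msol>0$. Then
\begin{equation}\label{amplitude}
\lim_{T\to+\infty}\frac1T\int_T^{2T}\!\!\int_I\big||Q(w,t)|-A_m(w)\big|^2\dd w\dd t=0,
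\end{equation}
and for each $s\in\R$,
\begin{equation}\label{wavenumber}
\lim_{T\to+\infty}\frac1T\int_T^{2T}\!\!\int_I\big|Q(w+st^{-\frac13},t)-\ee^{\frac23\ii sw}Q(w,t)\big|^2\dd w\dd t=0.
\end{equation}
\end{theorem}

The proof is in Section~\ref{s:strong}. Thus $q^\xi$ is locally a plane wave with amplitude $A_m(w)t^{-1/3}$ and wavenumber $\frac23wt^{-1/3}$, as is the leading term in \cite[Theorem 1.22]{BM}. In this generality we obtain neither a rate nor the absolute phase, and we do not know whether the time average can be removed.

\begin{corollary}[Slow decay]\label{c:slow}
If $\nu$ has a real atom of mass $m$, then for $2<p\le\infty$,
\[
\liminf_{t\to+\infty}t^{\frac13-\frac2{3p}}\|q(\diamond,t)\|_{L^p}\ge\|A_m\|_{L^p}.
\]
\end{corollary}
\begin{proof}
By \eqref{law}, $|Q|^2\to A_m^2$ as distributions on $w\ne0$. The $L^{p/2}$ norm is lower semicontinuous under this convergence.
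\end{proof}

\begin{corollary}[Slowest possible spreading]\label{c:spread}
Let $q$ be solitonless, and let $m_*:=\max_{\xi\in\R}\nu(\{\xi\})$. For every $L>0$,
\[
\lim_{t\to+\infty}\ \sup_{x\in\R}\int_{|y-x|<Lt^{2/3}}|q(y,t)|^2\dd y=\int_{-L}^LA_{m_*}(w)^2\dd w.
\]
\end{corollary}
\begin{proof}
The lower bound follows from \eqref{law}. For the upper bound take $t_n\to+\infty$ and any centers $x_n$. Along a subsequence, $-x_n/(2t_n)\to\xi\in[-\infty,+\infty]$. If $\xi$ is infinite, \eqref{law} bounds the limiting mass in the window by an arbitrarily remote tail of $\nu$. Otherwise we may assume that $(x_n+2\xi t_n)t_n^{-2/3}\to w\in[-\infty,+\infty]$. If $w=+\infty$, \eqref{law} bounds the limiting mass by $\nu([\xi',\xi))$ for every $\xi'<\xi$, so it is zero. The case $w=-\infty$ is symmetric. If $w$ is finite, the limiting mass is $\int_{w-L}^{w+L}A_m^2\le\int_{-L}^LA_{m_*}^2$, where $m=\nu(\{\xi\})$.
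\end{proof}

So a solitonless solution retains no mass in windows of length $o(t^{2/3})$, and it retains mass in windows of length $O(t^{2/3})$ if and only if $\nu$ has a real atom.

\subsection{Solutions with real atoms}
We first place the rogue waves in this picture. The three asymptotic regimes of \cite[Theorems 1.18, 1.22, and 1.25]{BM} leave gaps near $w=\pm\wc$, so they do not determine the supremum of $|\Psi|$. The following result closes these gaps at leading order.

\begin{theorem}[Uniform law for rogue waves]\label{t:rogue}
Every general rogue wave of infinite order with mass $8$ has $a(\lambda)=\ee^{-4\ii/\lambda}$, that is, $\nu=8\delta_0$. Moreover,
\begin{equation}\label{uniform}
\lim_{t\to+\infty}\ \sup_{w\in\R}\big|t^{\frac13}|\Psi(wt^{\frac23},t)|-A_8(w)\big|=0.
\end{equation}
Consequently $t^{\frac13-\frac2{3p}}\|\Psi(\diamond,t)\|_{L^p}\to\|A_8\|_{L^p}$ for $2\le p\le\infty$. In particular, $\|\Psi(\diamond,t)\|_{L^\infty}\sim(2/t)^{1/3}$.
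\end{theorem}

The proof is in Section~\ref{s:rogue}. It follows that Corollary~\ref{c:slow} is sharp, and that the rogue waves maximize the limit in Corollary~\ref{c:spread} among solitonless solutions of the same mass. Their slow spatial decay, however, is not needed for slow temporal decay.

\begin{theorem}[Anomalous decay in the Schwartz class]\label{t:Schwartz}
For every $m>0$ there is a solitonless solution with Schwartz initial data and $\nu(\{0\})=m$. It satisfies $\liminf_{t\to+\infty}t^{1/3}\|q(\diamond,t)\|_{L^\infty}\ge(m/4)^{1/3}$.
\end{theorem}

Hence the $O(t^{-1/2})$ decay of generic solitonless solutions \cite{BJM} fails without genericity, however smooth the data and however high the power of their spatial decay. Real atoms can also be combined with any other spectral content.

\begin{theorem}[Insertion of an atom]\label{t:insert}
Let $q$ be a solution, $\xi,t_0\in\R$, and $m>0$. There is a solution $\tilde q$ with spectral measure $\nu+m\delta_\xi$ such that $\|\tilde q(\diamond,t)-q(\diamond,t)\|_{L^\infty}\le m/2$ for all $t$, with equality at $t=t_0$.
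\end{theorem}

Theorems~\ref{t:Schwartz} and \ref{t:insert} are proved in Section~\ref{s:construct}. Part (b) of the next corollary shows that the uniform convergence \eqref{uniform} does not extend to all solutions, even when $\nu=8\delta_0$.

\begin{corollary}[Density, and failure of uniformity]\label{c:generic}
{\rm(a)} Initial data with a real atom are dense in $L^2(\R)$.
{\rm(b)} Let $\mathcal I$ be the closed subset of $L^2(\R)$ on which $\nu=8\delta_0$, and let $0<\varepsilon(t)\to0$. Then $\limsup_{t\to+\infty}\|q(\diamond,t)\|_{L^\infty}/\varepsilon(t)=\infty$ for a dense $G_\delta$ set of data in $\mathcal I$.
\end{corollary}
\begin{proof}
As $m\to0$ in Theorem~\ref{t:insert}, $\tilde q(\diamond,0)\to q(\diamond,0)$ weakly and the norms converge. This proves (a). For (b), let $C_n\subset\mathcal I$ be the closed set on which $\|q(\diamond,t)\|_{L^\infty}\le n\varepsilon(t)$ for all $t\ge n$. Given $q$ with data in $C_n$ and $0<B<1$, the solution $Bq(Bx,B^2t)$ has spectral measure $8B\delta_0$ and tends to zero in $L^\infty$. Insert an atom of mass $8(1-B)$ at $0$, with $t_0$ so large that the result lies outside $C_n$. As $B\uparrow1$ the new data converge to $q(\diamond,0)$, as in (a). Thus $C_n$ is nowhere dense, and Baire's theorem applies.
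\end{proof}

\subsection{Method of proof}
We replace steepest descent by a maximum principle. On the scale $\lambda\sim t^{-1/3}$, the functions $t^{-1/3}\ln\ell_j$ have subharmonic limits, the largest two of which agree. This way of exploiting a linear relation among analytic functions goes back to Eremenko and Sodin \cite{ES}. We compare the limits with a model built from the $g$-function of \cite{BLM,BM}. The comparison is patterned on the subharmonicity of the distance between harmonic maps into a tree \cite{GS}. It gives lower bounds for both $M^-$ and $M^+$, and conservation of mass turns them into equalities.

\section{Asymptotic behavior of the mass for large $t$}\label{s:mass}
Here we prove Theorem~\ref{t:law}. After a Galilean boost we may assume that $\xi=0$. Fix $w\ne0$, put $x=wt^{2/3}$, and abbreviate $\nu_t^\pm:=\nu^\pm_{x,t}$. These measures have bounded mass, so every sequence $t\to+\infty$ has a subsequence along which they converge vaguely on $\HH$. We use freely the fact that an almost-everywhere inequality between two subharmonic functions, or two superharmonic functions, holds everywhere.

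\subsection{Potentials}
Let $\mu^{[N]}$ denote the image of $\mu$ under $\zeta\mapsto N\zeta$. By homogeneity of $K$,
\begin{equation}\label{dilate}
N^{-1}U[\mu](z/N)=U[\mu^{[N]}](z).
\end{equation}
If $\mu$ is finite, then $\mu^{[N]}\to\mu(\{0\})\delta_0$ vaguely as $N\to\infty$.

\begin{lemma}\label{l:pot}
Let $u,u_1,u_2$ be nonnegative superharmonic functions with measures $\mu,\mu_1,\mu_2$, and let $\Delta\subset\C$ be an open disk.
\begin{enumerate}[\rm(a)]
\item $\|U[\mu]\|_{L^1(\Delta\cap\C_+)}\le C_\Delta\|\mu\|$. Vague convergence of measures of bounded mass implies convergence of their potentials in $L^1(\Delta\cap\C_+)$.
\item If $2\eta u(\ii\eta)\to\ell<\infty$ as $\eta\to+\infty$, then $u=U[\mu]$ and $\|\mu\|=\ell$.
\item If $u_1\le u_2+C\eta$ on $\Delta\cap\C_+$, then $\mu_1\le\mu_2$ on $\Delta\cap\R$. If $u_1\le u_2+C$ there, then $\mu_1(\{\zeta\})\le\mu_2(\{\zeta\})$ for all $\zeta\in\Delta\cap\HH$.
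\end{enumerate}
\end{lemma}
\begin{proof}
Both formulae in \eqref{kernel} can be written as
\[
K(\lambda,\zeta)=\frac14\int_{-1}^1\Im\frac1{\Re\zeta+\ii s\Im\zeta-\lambda}\dd s.
\]
Since $1/\lambda$ is locally integrable, $\zeta\mapsto K(\diamond,\zeta)$ is a continuous map from $\HH$ to $L^1(\Delta\cap\C_+)$ that vanishes at infinity. This gives (a).

In (b), the coefficient $c$ must vanish, and $\mu$ is finite by Fatou's lemma. The mean of $2\eta u(\ii\eta)$ over $[r,2r]$ is $\int k(\zeta/r)\dd\mu(\zeta)$, where $k(\zeta):=\int_1^22\eta K(\ii\eta,\zeta)\dd\eta$ is bounded and continuous with $k(0)=1$. Let $r\to\infty$.

For (c), note that $K\le\eta/(2|\lambda-\zeta|^2)$ and $\int_\R K(s+\ii\eta,\zeta)\dd s=\frac\pi2\min\{1,\eta/\Im\zeta\}$. Hence $\mu|_\R$ is the vague limit of $\frac2\pi u(s+\ii\eta)\dd s$ as $\eta\downarrow0$. For $\zeta\in\C_+$, the mean of $u$ over $|\lambda-\zeta|=r$, divided by $\ln(1/r)$, tends to $\mu(\{\zeta\})/(4\Im\zeta)$ as $r\downarrow0$. Both assertions follow.
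\end{proof}

\subsection{The spectrum away from the origin}
Let $S^-$ consist of the points of $\HH$ with $\Re\zeta>0$, together with the ray $\ii(0,\infty)$ if $w>0$. Let $S^+:=\HH\setminus(S^-\cup\{0\})$.

\begin{proposition}\label{p:outer}
If $\nu_t^\pm\to\mu^\pm$ vaguely along a sequence $t\to+\infty$, then $\mu^\pm\ge\nu$ on $S^\pm$.
\end{proposition}
\begin{proof}
We treat $\mu^-$. For $\mu^+$ one exchanges $\bj^-$ with $\bj^+$ and $\theta$ with $-\theta$. By Montel's theorem we may assume that $\bj^-\to\bj_\infty$ locally uniformly in $\C_+$. By Lemma~\ref{l:pot}(a), $-\ln|\bj_\infty|=U[\mu^-]$.

Fix $s>0$ and let $\Delta_r$ be the disk of radius $r$ about $s$. For large $t$ we have $\Im\theta=\eta(x+2t\Re\lambda)\ge\frac12st\eta$ on $\Delta_{s/2}\cap\C_+$. Set $H:=\max\{0,\ln\|\bE\|-\Im\theta\}$ on this half-disk and $H:=0$ on the rest of $\Delta_{s/2}$. Since $\bE$ is unitary on $\R$, the function $H$ is continuous and subharmonic. By \eqref{Ebound}, $H\le\ln2+U[\nu]$ on the upper half-disk, so its $L^1$ norm is bounded independently of $t$. The sub-mean inequality gives $H\le C$ on $\Delta_{s/4}$. Comparison with the harmonic measure of the upper semicircle then gives $H\le C'\eta$ on $\Delta_{s/8}\cap\C_+$. There the inequality $\ell_1\le\ell_3+\ell_2$ yields
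\[
|\bj_0^+||\bj^-|\le|a|\ee^{C'\eta}+\ee^{-st\eta}.
\]
In the limit, $U[\nu]\le U[\mu^-+\nu^+_{0,0}]+C'\eta$. Since $\nu^+_{0,0}(\R)=0$, Lemma~\ref{l:pot}(c) shows that $\mu^-\ge\nu$ on $(0,\infty)$.

Now let $\zeta\in S^-$ be an eigenvalue of multiplicity $k$. Then $\Im\theta(\zeta)\ge ct^{2/3}$ for some $c>0$ and all large $t$. Choose $\bn$ with $W^+(\zeta)\ne0$. By \eqref{three}, $W^+\bj^-+W^-\ee^{2\ii\theta}\bj^+$ vanishes to order at least $k$ at $\zeta$. The first $k$ Taylor coefficients of the second term are $O(t^k\ee^{-2ct^{2/3}})$. So $\bj_\infty$ vanishes to order at least $k$, and $\mu^-(\{\zeta\})\ge4k\Im\zeta=\nu(\{\zeta\})$.
\end{proof}

\subsection{Spectral curve and model functions}
Suppose that $m>0$ and $|w|<\wc$. Following \cite[Section 4.2]{BLM} and \cite[Section 3.1]{BM}, where $m=8$, consider the two-valued function
\begin{equation}\label{hdef}
h(z):=\frac{R(z)^3}z,\qquad R(z)^2:=z^2+\tfrac23wz+\rho^2,\qquad h'(z)=\frac{2z^2+\frac13wz-\rho^2}{z^2}R(z).
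\end{equation}
Its only branch point in $\HH$ is $Z_0:=-\frac13w+\ii A_m(w)$. The quadratic factor of $h'$ has simple real roots $Z_1<0<Z_2$. The function $|\Im h|$ is single-valued, and it vanishes on $\R\setminus\{0\}$. We have $h=\pm m/(4z)+O(1)$ as $z\to0$. On the branch with $R\sim z$,
\begin{equation}\label{hinf}
h(z)=z^2+wz+\Big(\frac{w^2}6+\frac{3\rho^2}2\Big)+\frac1{2z}\int_0^wA_m(s)^2\dd s+O(z^{-2}),\qquad z\to\infty.
\end{equation}

\begin{lemma}\label{l:arcs}
The set $\Gamma:=\{z\in\C_+:\Im h=0\}$ consists of three arcs that meet only at $Z_0$ and join it to $Z_1$, $Z_2$, and $\infty$. The two bounded arcs lie in a disk $|z|<r_0$ independent of $w$.
\end{lemma}
\begin{proof}
Neither $h$ nor $h'$ vanishes in $\C_+\setminus\{Z_0\}$. So $\Gamma\setminus\{Z_0\}$ is a disjoint union of smooth curves, along each of which the rational function $h^2$ is positive and strictly monotone. No such curve is closed, and none has both ends at $Z_0$. Three ends occur at $Z_0$, a triple zero of $h^2$. A local branch of $h$, viewed as a map to the Riemann sphere, is real on $\R$ and is locally univalent at each point of $\R\cup\{\infty\}$ except $Z_1$, $Z_2$, and $\infty$, where its local degree is two. Hence exactly one end occurs at each of these three points, and there are no other ends. This proves the first assertion.

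Since $zh'/h\to2$ as $z\to\infty$ uniformly in $w$, every sufficiently large upper semicircle contains exactly one point of $\Gamma$. That point lies on the unbounded arc.
\end{proof}

Let $D_1$, $D_2$, $D_3$ be the components of $\C_+\setminus\Gamma$ adjacent to $(-\infty,Z_1)$, $(Z_2,+\infty)$, $(Z_1,Z_2)$, respectively. Define three continuous functions on $\C_+$ by
\[
v_j^0:=-|\Im h|\ \text{ on }D_j,\qquad v_j^0:=|\Im h|\ \text{ elsewhere}.
\]
They are harmonic off $\Gamma$. A local branch of $\Im h$ changes sign across each arc. Therefore, if $\{i,j,k\}=\{1,2,3\}$, then near the open arc that separates $D_i$ from $D_j$,
\begin{equation}\label{interface}
v_i^0=-v_j^0\ \text{ is harmonic, and }\ v_k^0=\max\{v_i^0,v_j^0\}.
\end{equation}
On $\C_+\setminus\overline{D_3}$ we use the branch \eqref{hinf}, so that $v_1^0=-v_2^0=\Im h$ there.

\subsection{The spectrum near the origin}
Put $N:=t^{1/3}$ and $\lambda=z/N$. Then $\Im\theta=N\phi(z)$, where $\phi(z):=\Im(wz+z^2)$. Also put $\alpha(z):=mK(z,0)=m\Im z/(2|z|^2)$, which is harmonic in $\C_+$.

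\begin{proposition}\label{p:inner}
Let $m>0$ and $|w|<\wc$. If $(\nu_t^\pm)^{[N]}\to\tilde\mu^\pm$ vaguely along a sequence $t\to+\infty$, then
\begin{equation}\label{inner}
U[\tilde\mu^\mp]=\tfrac12\alpha\pm(\phi-\Im h)\quad\text{on }\C_+\setminus\overline{D_3}.
\end{equation}
In particular, $\|\tilde\mu^-\|=\int_{-\infty}^wA_m^2$ and $\|\tilde\mu^+\|=\int_w^{+\infty}A_m^2$.
\end{proposition}
\begin{proof}
By \eqref{Ebound}, \eqref{dilate}, and Lemma~\ref{l:pot}(a), the subharmonic functions $N^{-1}\ln\|\bE(z/N)\|$ are nonnegative and bounded in $L^1_{\rm loc}(\C)$. A subsequence converges in $L^1_{\rm loc}(\C)$ to a subharmonic function $\beta$ \cite[Theorem 4.1.9]{Hormander}. Being subharmonic on all of $\C$, $\beta$ is bounded above near $z=0$.

Also, $-N^{-1}\ln|a(z/N)|\to\alpha$ and $N^{-1}\ln|\bj_0^\pm(z/N)|\to0$ in $L^1_{\rm loc}(\C_+)$, the latter because $\nu^\pm_{0,0}(\{0\})=0$. Hence $N^{-1}\ln\ell_j+\frac12\alpha$ converges, almost everywhere along a further subsequence, to the subharmonic function $v_j$, where
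\[
v_1:=\phi-U[\tilde\mu^-]+\tfrac12\alpha,\qquad v_2:=-\phi-U[\tilde\mu^+]+\tfrac12\alpha,\qquad v_3:=\beta-\tfrac12\alpha.
\]
The triangle inequalities for \eqref{triangle} and the inequality $|a|\le|\bj^-||\bj^+|$ give
\begin{equation}\label{tropical}
v_k\le\max\{v_i,v_j\}\quad\text{for }\{i,j,k\}=\{1,2,3\},\qquad v_1+v_2\ge0.
\end{equation}

Consider $d:=\max_{j}(v_j-v_j^0)$. It is upper semicontinuous on $\C_+$ and subharmonic off $\Gamma$. Near the open arc between $D_i$ and $D_j$, \eqref{interface} and \eqref{tropical} imply
\begin{equation}\label{drop}
v_k-v_k^0\le\max\{v_i,v_j\}-\max\{v_i^0,v_j^0\}\le\max\{v_i-v_i^0,v_j-v_j^0\}.
\end{equation}
So the index $k$ can be omitted from the maximum there, and the other two terms are subharmonic. Thus $d$ is subharmonic on $\C_+\setminus\{Z_0\}$.

We next examine $d$ at the boundary. We have $v_j\le|\phi|+\frac12\alpha$ for $j=1,2$, and by \eqref{tropical} also for $j=3$.
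\begin{itemize}
\item At a nonzero real point, $d\le|\phi|+\frac12\alpha+|\Im h|\to0$.
\item Points of $\C_+$ near $0$ lie in $D_3$, and there $|\Im h|=\frac12\alpha+O(1)$. So $v_1-v_1^0$, $v_2-v_2^0$, and $v_3-v_3^0=\beta+O(1)$ are bounded above.
\item Near $\infty$, \eqref{drop} holds with $k=3$. By \eqref{hinf}, $d\le|\phi-\Im h|+\frac12\alpha\to0$.
\end{itemize}
Hence $d$ is bounded above, and its upper limit is nonpositive at every boundary point of $\C_+\setminus\{Z_0\}$ except possibly $0$ and $Z_0$. For subharmonic functions bounded above, the maximum principle tolerates finitely many exceptional boundary points \cite[Theorem 3.6.9]{Ransford}. Therefore $d\le0$ on $\C_+\setminus\{Z_0\}$.

Outside $\overline{D_3}$ this gives $v_1\le\Im h$ and $v_2\le-\Im h$. Since $v_1+v_2\ge0$, both are equalities, which is \eqref{inner}. Finally, \eqref{hinf} and Lemma~\ref{l:pot}(b) give $\|\tilde\mu^\mp\|=\frac12m\pm\int_0^wA_m^2$.
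\end{proof}

\subsection{Asymptotics as $t\to+\infty$}
We claim that
\begin{equation}\label{lower}
\liminf_{t\to+\infty}M^-\ge\nu(S^-)+\int_{-\infty}^wA_m^2,\qquad
\liminf_{t\to+\infty}M^+\ge\nu(S^+)+\int_w^{+\infty}A_m^2.
\end{equation}
Let $\delta>0$. Vague convergence is lower semicontinuous on open sets, so Proposition~\ref{p:outer} gives $\liminf\nu_t^\pm(\{|\zeta|>\delta\})\ge\nu(S^\pm\cap\{|\zeta|>\delta\})$. If $|w|<\wc$, Proposition~\ref{p:inner} shows that $\liminf\nu_t^\pm(\{|\zeta|<\delta\})$ is at least the corresponding integral in \eqref{lower}, because the disks $|z|<N\delta$ exhaust the plane. Adding these bounds, using $M^\pm=\|\nu_t^\pm\|$, and letting $\delta\downarrow0$ proves \eqref{lower} when $|w|<\wc$. If $m=0$, only the first bound is needed. If $w\ge\wc>0$, the inequality for $M^+$ again needs only the first bound, while that for $M^-$ follows from the case $0<w<\wc$ by monotonicity in $x$. The case $w\le-\wc<0$ is symmetric.

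The right-hand sides in \eqref{lower} add up to $\nu(S^-)+\nu(S^+)+m=\|\nu\|=M^-+M^+$. So both limits exist and equal the lower bounds. This is \eqref{law} for $w\ne0$. If $\msol=0$, the case $w=0$ follows by monotonicity, and Theorem~\ref{t:law} is proved.

\section{Asymptotic behavior of the amplitude and wavenumber}\label{s:strong}
We now prove Theorem~\ref{t:strong}, again with $\xi=0$. The argument uses the familiar device of obtaining strong convergence from weak limits and strict convexity.

By Theorem~\ref{t:law}, the part of $I$ outside a sufficiently large compact subset of $\{0<|w|<\wc\}$ contributes arbitrarily little to the limits \eqref{amplitude} and \eqref{wavenumber}. We may therefore assume that $m>0$ and that $I\subset\{0<|w|<\wc\}$. Put $T=N^3$ and
\[
q_N(y,\tau):=Nq(N^2y,N^3\tau),\qquad \mathcal A(y,\tau):=\tau^{-\frac13}A_m(y\tau^{-\frac23}),\qquad \kappa:=\frac y{3\tau}.
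\]
Then $w=y\tau^{-2/3}$ and $Q=\tau^{1/3}q_N$. Let $\Omega$ be an open set, relatively compact in $\{\tau>0,\ 0<|w|<\wc\}$, that contains $\{1\le\tau\le2,\ w\in I\}$. It suffices to prove the result along a subsequence of an arbitrary sequence $N\to\infty$.

\subsection{Local conservation laws}
Let $z=\chi+\ii\eta\in\C_+$; in this section $\eta$ is the imaginary part of $z$. Write $\bj^-(z/N;N^2y,N^3\tau)=(f,g)^\top$ and
\[
u_N:=-\frac1N\ln|\bj^-|,\qquad p:=\frac{|g|^2}{|\bj^-|^2},\qquad \omega:=\frac{gf^*}{|\bj^-|^2},\qquad\text{so that }|\omega|^2=p(1-p).
\]
For Schwartz solutions, \eqref{ZS} and the time equation \eqref{Lax-t} give
\begin{gather}
\partial_yu_N=2\eta p,\qquad \partial_\tau u_N=4\chi\eta p+2\eta\Im(q_N\omega),\label{cons1}\\
N^{-1}\partial_yp=-2\Re(q_N\omega)-4\eta p(1-p),\label{cons2}\\
N^{-1}\partial_y\omega=2\ii\chi\omega-(1-2p)(q_N^*+2\eta\omega).\label{cons3}
\end{gather}
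No derivative of $q$ appears here. By approximation and Proposition~\ref{p:Jost}, these identities hold as distributions for every solution.

\subsection{Weak limits}
Let $R^2:=(z+\kappa)^2+\mathcal A^2=z^2+2\kappa z+\rho^2\tau^{-2/3}$, with $R\sim z$. Choose a closed disk $\Delta\subset\{0<\eta<1\}$ so far to the right that $|\tau^{1/3}z|>r_0$ and $\Re R>2$ on $\Delta\times\Omega$. For each $(y,\tau)\in\Omega$, Proposition~\ref{p:inner} with $t=N^3\tau$ shows that $u_N$ converges in $L^1(\Delta)$ to
\[
u_0:=\tfrac12\alpha(z)+\Im\big(yz+\tau z^2-\tau R^3/z\big).
\]
The $L^1(\Delta)$ norms are uniformly bounded by Lemma~\ref{l:pot}(a), so the convergence holds in $L^1(\Delta\times\Omega)$. After passing to a subsequence we can fix one $z\in\Delta$ for which $u_N\to u_0$ in $L^1(\Omega)$. Differentiation gives
\[
\partial_yu_0=\Im(z+\kappa-R),\qquad \partial_\tau u_0=\Im\big((z-\kappa)(z+\kappa-R)\big).
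\]

Let $\varrho:=\ii(z+\kappa-R)/\mathcal A$, so that $1/\varrho=\ii(z+\kappa+R)/\mathcal A$. Define smooth functions on $\Omega$ by
\[
p_0:=\frac{|\varrho|^2}{1+|\varrho|^2},\qquad \omega_0:=\frac\varrho{1+|\varrho|^2},\qquad \gamma:=-2\Re R,\qquad c:=\mathcal A\Big(\varrho+\frac1{\varrho^*}\Big)=-2\eta+\ii\gamma.
\]
Then $\mathcal A=c\omega_0^*$, $\mathcal A\omega_0=cp_0(1-p_0)$, $\mathcal A\varrho=cp_0$, and $\mathcal A/\varrho=c^*(1-p_0)$. Adding the last two relations gives
\begin{equation}\label{gamma}
\gamma(2p_0-1)=2(\chi+\kappa).
\end{equation}
It follows that
\[
\partial_yu_0=-\Re(cp_0)=2\eta p_0,\qquad
\partial_\tau u_0=-\Re((z-\kappa)cp_0)=4\chi\eta p_0+2\eta\Im(\mathcal A\omega_0).
\]
Comparing with \eqref{cons1}, and using \eqref{cons2} and Theorem~\ref{t:law}, we obtain four limits in the sense of distributions on $\Omega$:
\begin{equation}\label{weak}
\begin{gathered}
|q_N|^2\to\mathcal A^2,\qquad p\to p_0,\qquad \Im(q_N\omega)\to\Im(\mathcal A\omega_0),\\
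\Re(q_N\omega)+2\eta p(1-p)\to0=\Re(\mathcal A\omega_0)+2\eta p_0(1-p_0).
\end{gathered}
\end{equation}

\subsection{Strong convergence}
By the choice of $\Delta$, $\gamma^2-4\eta^2>12$. Expanding the squares gives
\begin{multline*}
|q_N-c\omega^*|^2+(\gamma^2-4\eta^2)(p-p_0)^2\\
=|q_N|^2+4\eta\big[\Re(q_N\omega)+2\eta p(1-p)\big]-2\gamma\Im(q_N\omega)+(\gamma^2-4\eta^2)(p-2pp_0+p_0^2).
\end{multline*}
The right-hand side is an affine function, with smooth coefficients, of the four quantities in \eqref{weak}. It therefore tends as a distribution to its value at $(q_N,p,\omega)=(\mathcal A,p_0,\omega_0)$, and the left-hand side shows that this value is zero. Since the left-hand side is a sum of nonnegative terms,
\[
q_N-c\omega^*\to0\quad\text{and}\quad p\to p_0\qquad\text{in }L^2_{\rm loc}(\Omega).
\]
Thus $|q_N|\to|c|\sqrt{p_0(1-p_0)}=\mathcal A$ in $L^2_{\rm loc}(\Omega)$, which proves \eqref{amplitude}.

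Substituting these limits in \eqref{cons3} and using \eqref{gamma}, we find that $N^{-1}\partial_y\omega+2\ii\kappa\omega\to0$ in $L^2_{\rm loc}(\Omega)$. Multiply by $\ee^{\ii Ny^2/(3\tau)}$ and integrate from $y$ to $y+s\tau^{1/3}/N$. Since $\kappa\tau^{1/3}=w/3$, this gives
\[
\omega(y+s\tau^{\frac13}/N,\tau)-\ee^{-\frac23\ii sw}\omega(y,\tau)\to0\qquad\text{in }L^2_{\rm loc}(\Omega).
\]
Because $q_N-c\omega^*\to0$ and $c$ is smooth, \eqref{wavenumber} follows.

\section{Uniform asymptotics for rogue waves of infinite order}\label{s:rogue}
This section proves Theorem~\ref{t:rogue}; here $\rho=2^{1/3}$ and $\wc=54^{1/3}$. Let $\mathbf G\in SU(2)$ have no zero entry, and let $\vartheta:=\theta+2/\lambda$. Let $\bP(\lambda;x,t,\mathbf G)$ be analytic for $|\lambda|\ne1$ and tend to $\Id$ at infinity, with exterior boundary value equal to the interior one times $\ee^{-\ii\vartheta\sigma_3}\mathbf G\ee^{\ii\vartheta\sigma_3}$. By definition, $\Psi:=2\ii\lim_{\lambda\to\infty}\lambda P_{12}$. From now on $\bP$ denotes the continuation of the exterior function to $\lambda\ne0$; it has determinant one. Besides \eqref{BMlaw} and the value of the mass, we use the following results of \cite{BM}.
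\begin{enumerate}[(i)]
\item $\Psi$ is smooth and satisfies \eqref{nls}. For each $\delta>0$, $\Psi=O(|x|^{-3/4})$ as $|x|\to\infty$, uniformly for $|x|\ge(\wc+\delta)|t|^{2/3}$ (Theorems 1.10 and 1.18, Corollary 1.19).
\item $\mathbf W:=\bP\ee^{-\ii\vartheta\sigma_3}$ solves \eqref{ZS} with $q=\Psi$. The matrix $\bL:=\lambda^2\mathbf W_\lambda\mathbf W^{-1}$ is a polynomial in $\lambda$ of degree at most three, and $L_{12}-2t\Psi\lambda^2$ has degree at most one (Section 1.2.4).
\item $\bP(\lambda;-x,t,\mathbf G)=\sigma_3\bP(-\lambda;x,t,\widetilde{\mathbf G})\ee^{4\ii\sigma_3/\lambda}\sigma_3$ for another admissible matrix $\widetilde{\mathbf G}$. In particular, $\Psi(-x,t)$ belongs to the same family (Proposition A.1).
\item For fixed $v\in[0,\wc^{-3/2})$, the matrix $\bP(x^{-1/2}z;x,vx^{3/2},\mathbf G)$ converges as $x\to+\infty$, uniformly on a neighborhood of $z=\infty$, to a diagonal matrix function that equals $\Id$ at $z=\infty$ (Sections 2.2 and 2.3).
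\end{enumerate}

\subsection{The spectral measure}
Since $\Psi$ is smooth with constant $L^2$ norm, it lies in $C(\R;L^2)$. By (i) it is bounded for bounded $t$. So it is a solution in our sense. By (iv) and (iii), for fixed $\lambda\in\C_+$ and $t=0$ we have $\bP\to\Id$ as $x\to+\infty$ and $\bP\to\ee^{4\ii\sigma_3/\lambda}$ as $x\to-\infty$. Therefore $\bj^-=\ee^{-4\ii/\lambda}\bP\be_1$ and $\bj^+=\bP\be_2$, so $a=\ee^{-4\ii/\lambda}$.

\subsection{The edges of the semicircle}
In view of \eqref{BMlaw}, (i), and (iii), to prove \eqref{uniform} it suffices to show that $t_n^{1/3}\Psi(w_nt_n^{2/3},t_n)\to0$ whenever $t_n\to+\infty$ and $w_n\to\wc$. We control the amplitude through the polynomial $\bL$, in the spirit of the amplitude bounds for finite-gap solutions in \cite{BT}.

Write $\bL(z;w,t)$ for the value of $\bL$ at $\lambda=t^{-1/3}z$ and $x=wt^{2/3}$. Then
\[
\bL=t^{-\frac13}z^2(\partial_z\bP)\bP^{-1}-\ii(2z^3+wz^2-2)\bP\sigma_3\bP^{-1}.
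\]
For fixed $w>\wc$, (iv) shows that $\bL\to-\ii(2z^3+wz^2-2)\sigma_3$ as $t\to+\infty$ on a large circle in the $z$-plane. Since $\bL$ is a cubic polynomial, this holds for every $z$.

By (ii), $\partial_x\bL=[\mathbf X,\bL]-\ii\lambda^2\sigma_3$. For real $\lambda$ the matrix $\mathbf X$ is skew-Hermitian, so the commutator term generates a unitary conjugation. Hence
\[
\big|\|\bL(z;w,t)\|-\|\bL(z;w',t)\|\big|\le z^2|w-w'|,\qquad z\in\R.
\]
Take $w'=w_n$ and $t=t_n$, let $n\to\infty$, and then let $w\downarrow\wc$. We obtain
\[
\limsup_{n\to\infty}|L_{12}(z;w_n,t_n)|\le|2z^3+\wc z^2-2|=(z+\rho)^2|2z-\rho|,\qquad z\in\R.
\]
The polynomials $L_{12}(\diamond;w_n,t_n)$ have degree at most two, and this inequality bounds their coefficients. Any limit of them has a double zero at $-\rho$ and a zero at $\rho/2$, so it vanishes identically. The coefficient of $z^2$, which is $2t_n^{1/3}\Psi(w_nt_n^{2/3},t_n)$, therefore tends to zero. This proves \eqref{uniform}.

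The two functions of $w$ in \eqref{uniform} have the same $L^2$ norm. So the convergence also holds in $L^2(\R)$, and hence in $L^p(\R)$ for $2\le p\le\infty$.

\section{Construction of solutions with real atoms}\label{s:construct}
We create an atom by letting an eigenvalue of high multiplicity approach the real axis. Iterated Darboux transformations of an arbitrary seed were used in \cite{BM22}, in a scaling where the seed disappears. Condensation of eigenvalues into an essential singularity of $a$ appears, for the vacuum seed on a lattice, in \cite{AK}.

\subsection{Darboux transformations}\label{s:Darboux}
Let $\epsilon>0$, and let $\bn$ be a unit vector for which the functions in \eqref{three} satisfy $W^\pm(\ii\epsilon)\ne0$. Let $\Pi(x,t)$ be the orthogonal projection onto $\bE(\ii\epsilon;x,t)\bn$, and set
\[
\mathbf D:=\Id-\frac{2\ii\epsilon}{\lambda+\ii\epsilon}\Pi,\qquad \hat q:=q+4\epsilon\Pi_{12}.
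\]
The classical Darboux theorem states that $\mathbf D$ maps solutions of \eqref{ZS} with potential $q$ to solutions with potential $\hat q$, and that $\hat q$ is a Schwartz solution of \eqref{nls} if $q$ is. Note that $|\hat q-q|\le2\epsilon$ and that $\|\mathbf D\|\le1$ on $\C_+$.

For a general solution and $\lambda=\ii\epsilon$, the vector $(f,g)^\top:=\ee^{\ii\theta}\bE\bn$ solves the system \eqref{fg} below. So it is bounded for $x\ge0$, and $g$ is square-integrable there and tends to zero. Its determinant with $\bj^+$ is $W^+$, so $f\to W^+\ne0$. With the symmetric argument for $x\le0$, this shows that $\Pi_{12}\in L^2(\R)$, that $\Pi\to\operatorname{diag}(1,0)$ as $x\to+\infty$, and that $\Pi\to\operatorname{diag}(0,1)$ as $x\to-\infty$. Consequently
\[
\hat\bj^\pm=\mathbf D\bj^\pm,\qquad \hat a=\frac{\lambda-\ii\epsilon}{\lambda+\ii\epsilon}\,a,\qquad \|\hat q\|_{L^2}^2=\|q\|_{L^2}^2+4\epsilon.
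\]
If Schwartz solutions converge to $q$, their transforms converge to $\hat q$ at each time in $L^2_{\rm loc}$, and hence in $L^2$ because the norms converge. Thus $\hat q$ is a solution. At $(x,t)=(0,0)$ the range of $\mathbf D-\Id$ is spanned by $\bn$, so $W^\pm$ are unchanged and the step can be repeated. After $k$ steps, $a$ has been multiplied by
\begin{equation}\label{Blaschke}
B_k(\lambda):=\Big(\frac{\lambda-\ii\epsilon}{\lambda+\ii\epsilon}\Big)^k,\qquad\text{and}\qquad B_k(\lambda)\to\ee^{-\ii m/(2\lambda)}\ \text{ if }k\to\infty,\ 4k\epsilon\to m.
\end{equation}

\subsection{Proof of Theorem~\ref{t:Schwartz}}
We hide the essential singularity behind a zero of infinite order of $|a|$ on the real line. Zhou \cite{Zhou} used such a zero to construct Schwartz potentials with infinitely many eigenvalues. We work at $t=0$ and use three classical facts about Schwartz potentials \cite[Part I, Chapters I and II]{FT}.
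\begin{itemize}
\item The matrix $\mathbf J:=[\bj^-,\bj^+]$ extends continuously to $\HH$, equals $\Id+O(\lambda^{-1})$ at infinity, and has unit columns on $\R$. The scattering coefficient $b(\lambda)$ is the inner product of these columns at $x=0$.
\item Every Schwartz function $b$ with $|b|<1$ is the scattering coefficient of a Schwartz potential for which $a$ has no zeros in $\HH$.
\item For each $n$, a linear combination of $\int s^{2n}\ln(1-|b(s)|^2)\dd s$ and the sum of $\Im(\zeta^{2n+1})$ over the eigenvalues equals $\|\partial_x^nq\|_{L^2}^2$ plus terms of lower order. By the Gagliardo-Nirenberg inequalities, these quantities and the mass bound $\|q\|_{H^n}$.
\end{itemize}

\subsubsection{Approximating potentials}
For $k\in\mathbb N\cup\{\infty\}$ put
\[
\varphi_k(s):=(s^2+k^{-1})^{-\frac14}\ee^{-s^2},\qquad b_k:=1-\ee^{-\varphi_k}.
\]
Each $b_k$ is a Schwartz function, including $b_\infty$, and $0<b_1\le b_k<1$ for finite $k$. Write $\mathcal C[\varphi](\lambda):=\frac1{2\pi\ii}\int_\R\frac{\varphi(s)}{s-\lambda}\dd s$ for $\lambda\in\C_+$, and use the same symbol for its boundary values. With $\epsilon=m/(4k)$ and $B_\infty:=\ee^{-\ii m/(2\lambda)}$, define
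\[
f_k:=B_k\exp\mathcal C[-\varphi_k],\qquad g_k:=\exp\mathcal C[\ln(1+b_k)].
\]
On $\R$ we have $|f_k|^2=1-b_k$ and $|g_k|^2=1+b_k$. Let $\bn:=(1,-1)^\top/\sqrt2$, and let $\Pi_0$ be the orthogonal projection onto $\bn$.

For finite $k$, start from the solitonless Schwartz potential with coefficient $b_k$. Its matrix $\mathbf J$ at $x=0$ equals $\mathbf F:=(f_k/B_k)\Pi_0+g_k(\Id-\Pi_0)$. Indeed, the columns of $\mathbf J$ and of $\mathbf F$ have the same Gram matrix on $\R$. So $\mathbf J\mathbf F^{-1}$ is unitary on $\R$, invertible on $\HH$, and tends to $\Id$, and it equals $\Id$ by reflection and Liouville's theorem. Now $W^\pm=\pm g_k/\sqrt2$ have no zeros, so we may apply $k$ Darboux steps. The result is a Schwartz potential $q_k$ with
\begin{equation}\label{Jk}
\mathbf J|_{x=0}=f_k\Pi_0+g_k(\Id-\Pi_0)=\frac12\begin{bmatrix}g_k+f_k&g_k-f_k\\g_k-f_k&g_k+f_k\end{bmatrix},\qquad a=f_kg_k.
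\end{equation}
Since $0\le-\ln(1-b_k^2)\le\varphi_\infty$ and $k\epsilon=m/4$, the sequence $q_k$ is bounded in every $H^n(\R)$.

Define $r_k:=(g_k-f_k)/(g_k+f_k)^*$ on $\R$. The functions $\varphi_k$ and $\ln(1+b_k)$ are bounded in $L^1$, and their $j$th derivatives are $O(|s|^{-1-j})$, uniformly in $k$. Splitting the integral with a smooth cutoff to $|s-\lambda|<|\lambda|/2$ shows that the $j$th derivatives of their Cauchy integrals are $O(|\lambda|^{-1-j})$ on $\R\setminus\{0\}$, uniformly in $k$. The same splitting shows that $f_k\to f_\infty$ and $g_k\to g_\infty$ pointwise there.

In particular, $|f_k-1|+|g_k-1|\le C/(1+|\lambda|)$ on $\R$. Together with $|g_k|-|f_k|\ge b_1>0$, this bounds $|g_k+f_k|$ below on $\R$, uniformly in $k$. By dominated convergence, $r_k\to r_\infty$ in $L^2(\R)$. Next, $|f_\infty|=\ee^{-\varphi_\infty/2}$ vanishes faster than any power at $0$, while the derivatives of $\ln f_\infty$ grow at most like powers. Also, $\ln(1+b_\infty)$ is a Schwartz function. Hence $f_\infty-1$, $g_\infty-1$, and $r_\infty$ lie in every $H^n(\R)$.

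\subsubsection{Spatial decay}
We use the standard positivity estimate for the Marchenko equation. Fix a finite $k$ and $x\ge0$. For the potential $q_k$ write $\bj^+=(F,G)^\top$ and $\bj_0^+=(F_0,G_0)^\top$, so that $r_k=F_0/G_0^*$. The maximum principle gives $|f_k/g_k|<1$ on $\HH$, so $G_0$ has no zeros there. For real $\lambda$ we have $\be_2=G_0^*(F_0,G_0)^\top-F_0(G_0^*,-F_0^*)^\top$. Applying $\bE\in SU(2)$ gives
\[
\begin{bmatrix}F\\G-1\end{bmatrix}-r_k\ee^{-2\ii\lambda x}\begin{bmatrix}G^*\\-F^*\end{bmatrix}=\frac{\ee^{-\ii\lambda x}\bE\be_2}{G_0^*}-\be_2.
\]
Because $x\ge0$, the right-hand side extends analytically to the lower half-plane and is $O(\lambda^{-1})$ there. So it is orthogonal in $L^2(\R)$ to $(F,G-1)^\top$, which lies in the Hardy space of $\C_+$. With $P_+$ the orthogonal projection onto that space,
\[
\int_\R\big(|F|^2+|G-1|^2\big)\dd\lambda=\int_\R r_k\ee^{-2\ii\lambda x}F^*\dd\lambda\le\|P_+(r_k\ee^{-2\ii\lambda x})\|_{L^2}\|F\|_{L^2}.
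\]
The left-hand side is $2\int_\R\Re(1-G)\dd\lambda$. By the Poisson formula and the analogue of \eqref{large-eta} for $\bj^+$, this equals $\lim_{\eta\to\infty}2\pi\eta\Re(1-G(\ii\eta))=\pi M^+(x,0)$. Therefore
\begin{equation}\label{tail}
\pi\int_x^{+\infty}|q_k|^2\dd y\le\|P_+(r_k\ee^{-2\ii\lambda x})\|_{L^2}^2\le\big(\|P_+(r_\infty\ee^{-2\ii\lambda x})\|_{L^2}+\|r_k-r_\infty\|_{L^2}\big)^2.
\end{equation}
The first norm on the right is a tail of the Fourier transform of $r_\infty$, so it is $O(x^{-n})$ for every $n$. Replacing $q_k(x)$ by $q_k(-x)^*$ conjugates $\mathbf J|_{x=0}$ by $\sigma_1$, which leaves \eqref{Jk} unchanged. Hence \eqref{tail} also bounds the mass of $q_k$ on $(-\infty,-x)$.

The Sobolev bounds and \eqref{tail} show that a subsequence of $q_k$ converges in $L^2(\R)$. The limit $q$ lies in every $H^n(\R)$, and $x^nq\in L^2(\R)$ for every $n$. So $q$ is a Schwartz function. By continuity, $a=f_\infty g_\infty$. This function has no zeros in $\C_+$, and $\nu=m\delta_0-\pi^{-1}\ln(1-b_\infty(s)^2)\dd s$. Corollary~\ref{c:slow} completes the proof.

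\subsection{Proof of Theorem~\ref{t:insert}}
By Galilean invariance and time translation we may take $\xi=t_0=0$. Choose $\bn=(\ee^{\ii\varphi},1)^\top/\sqrt2$ so that $W^\pm\not\equiv0$ and the measures of $-\ln|W^\pm|$ have no atom at $0$. This is possible. If the condition failed for $W^+$ at two values of $\ee^{\ii\varphi}$, then both would satisfy $|W^+|\le\ee^{-cK(\lambda,0)}$ for some $c>0$. This would give $u^+(\lambda;0,0)\ge cK(\lambda,0)-C$, contradicting $\nu^+_{0,0}(\R)=0$ by Lemma~\ref{l:pot}(c). The same argument applies to $W^-$.

Choose $\epsilon_k$ with $W^\pm(\ii\epsilon_k)\ne0$ and $4k\epsilon_k\uparrow m$, and let $q_k$ be the result of $k$ Darboux steps with $\epsilon=\epsilon_k$. Then $|q_k-q|\le2k\epsilon_k$, with equality at $(0,0)$. Differentiating the projections by means of \eqref{ZS} gives $|\partial_x(q_k-q)|\le Cm(m+|q|)$. So along a subsequence, $(q_k-q)(\diamond,0)$ converges locally uniformly.

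We show that no mass escapes to infinity at $t=0$. Let $x_k\to+\infty$ along a subsequence, and let $\mu$ be a vague limit of the measures $\nu^-_{x_k,0}$ belonging to $q_k$. Since $\|\mathbf D\|\le1$, the Jost vectors of $q_k$ satisfy $|\bj_k^-(\lambda;x_k,0)|\le|\bj^-(\lambda;x_k,0)|\to|a|$. Hence $U[\mu]\ge U[\nu]$, and $\mu\ge\nu$ by Lemma~\ref{l:pot}(c). Moreover, \eqref{ZS} gives $\|\bE(\lambda;x,0)\|\le\ee^{\eta|x|}$ for every potential, so by \eqref{three},
\[
|W^+||\bj_k^-(\lambda;x_k,0)|\le|aB_k|+\ee^{-2\eta x_k}.
\]
By \eqref{Blaschke}, $U[\mu]-\ln|W^+|\ge U[\nu+m\delta_0]$. Lemma~\ref{l:pot}(c) and the choice of $\bn$ give $\mu(\{0\})\ge\nu(\{0\})+m$. Thus $\|\mu\|\ge\|\nu\|+m$. The total mass of $q_k$ is at most $\|\nu\|+m$, so its mass on $(x_k,+\infty)$ tends to zero. The argument at $-\infty$ is symmetric.

Therefore $q_k(\diamond,0)$ converges in $L^2(\R)$ along the chosen subsequence. Let $\tilde q$ be the solution with the limiting data. By \eqref{Blaschke} its spectral measure is $\nu+m\delta_0$. Continuous dependence gives $|\tilde q-q|\le m/2$ almost everywhere at each time. At $t=0$ the difference is continuous and has modulus $m/2$ at $x=0$. This proves Theorem~\ref{t:insert}.

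\appendix
\section{Elementary properties of the Jost solutions}\label{a:elementary}
The vector $\sigma_1\bj^+(\lambda;-x,t)$ is the vector $\bj^-$ for the potential $q(-x,t)^*$. So in the first two proofs it suffices to consider $\bj^-=(f,g)^\top$, for which \eqref{ZS} becomes
\begin{equation}\label{fg}
f_x=qg,\qquad g_x=2\ii\lambda g-q^*f,\qquad\text{whence}\qquad\partial_x\big(|f|^2+|g|^2\big)=-4\eta|g|^2.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:Jost}]
Consider the integral equations
\begin{equation}\label{Volterra}
f(x)=1+\int_{-\infty}^xqg\dd y,\qquad g(x)=-\int_{-\infty}^x\ee^{2\ii\lambda(x-y)}q^*f\dd y.
\end{equation}
The function $k(x):=|q(x)|\int_{-\infty}^x\ee^{-2\eta(x-y)}|q(y)|\dd y$ satisfies $\|k\|_{L^1}\le\|q\|_{L^2}^2/(2\eta)$, and the $n$th term of the iteration series for $f$ is bounded by $\|k\|_{L^1}^n/n!$. This gives existence, analyticity, and continuous dependence. By \eqref{fg}, the norm of any solution is nonincreasing in $x$, which gives uniqueness and $|\bj^-|\le1$. A nontrivial solution of a linear system never vanishes.

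As a convolution of two $L^2$ functions, $g$ tends to zero as $x\to+\infty$. The Wronskian $a$ is independent of $x$, so $a=\lim_{x\to+\infty}f$ and $|\bj^-|\to|a|$. For $\lambda=\ii\eta$ with $\eta\to+\infty$, \eqref{Volterra} shows that
\begin{equation}\label{large-eta}
\bj^-\to\be_1\ \text{ uniformly},\qquad 2\eta g\to-q^*\ \text{ in }L^2(\R),\qquad 2\eta(1-f)\to M^-.
\end{equation}
In particular $a\not\equiv0$. For Schwartz solutions it is classical \cite{ZS,FT} that $\bj^\pm\ee^{\pm\ii\theta}$ also solve
\begin{equation}\label{Lax-t}
\boldsymbol\psi_t=\begin{bmatrix}-\ii\lambda^2+\frac\ii2|q|^2&\lambda q+\frac\ii2q_x\\-\lambda q^*+\frac\ii2q_x^*&\ii\lambda^2-\frac\ii2|q|^2\end{bmatrix}\boldsymbol\psi,
\end{equation}
so that $a$ is independent of $t$. This extends to all solutions by continuity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:trace}]
By \eqref{fg}, $u^-=2\eta\int_{-\infty}^x|g|^2|\bj^-|^{-2}\dd y$. For $x=+\infty$ the same formula gives $-\ln|a|$. By \eqref{large-eta}, $2\eta u^-(\ii\eta)\to M^-$ and $-2\eta\ln|a(\ii\eta)|\to\|q\|_{L^2}^2$. Lemma~\ref{l:pot}(b) now gives the representations and the total masses. For $x'<x$ we also have $u^-(\lambda;x,t)\le u^-(\lambda;x',t)+2(x-x')\eta$. By Lemma~\ref{l:pot}(c), $\nu^-_{x,t}(\R)\le M^-(x',t)$, which tends to zero as $x'\to-\infty$.
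\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:transfer}]
For a Schwartz solution let $\bE$ be the simultaneous solution of \eqref{ZS} and \eqref{Lax-t} with $\bE(\lambda;0,0)=\Id$. It is entire, has the stated determinant and symmetry, and maps $\bj_0^\pm$ to $\bj^\pm\ee^{\pm\ii\theta}$. Applying it to Cramer's identity $a\bn=W^+\bj_0^-+W^-\bj_0^+$ gives \eqref{three}. That formula writes $a\bE$ as the sum of two rank-one matrices with norms $\ell_1$ and $\ell_2$. The triangle inequalities and \eqref{Ebound} follow.

Approximate a general solution by Schwartz solutions, and fix $(x,t)$. By \eqref{Ebound} and Lemma~\ref{l:pot}(a), the subharmonic functions $\ln\|\bE\|$ of the approximants are bounded in $L^1_{\rm loc}(\C)$. They are therefore locally uniformly bounded, and the matrices form a normal family. Any limit satisfies $\bE\bj_0^\pm=\bj^\pm\ee^{\pm\ii\theta}$. This determines it wherever $a\ne0$, and hence everywhere, and it shows that the limit solves \eqref{ZS}. The other properties pass to the limit. The same compactness argument gives continuous dependence on the data.
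\end{proof}

\end{document}
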